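\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\RR}{{\cal R}}
\newcommand{\CC}{{\cal C}}
\newcommand{\KK}{{\cal K}}
\newcommand{\FF}{{\cal F}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\eop}{\hfill{$\Box$}\vspace{.4cm}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}

\title{A necessary and sufficient condition for strict inequalities of critical values on Gilbert's graph and on quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adding vertices and edges to a percolation process by a local rule cannot raise its critical value. Some rules lower it, and others leave it unchanged.

We determine which monotone rules do which, on Gilbert's graph in every dimension $d\ge2$, and for site percolation on every one-ended unimodular quasi-transitive graph, whatever its growth. The critical value drops if and only if the rule is able to join two infinite open paths that move apart. This condition is also sufficient for rules that are not monotone. As consequences, we characterise when adding edges to such a graph lowers $p_c^{\rm site}$, and show that every essential enhancement of Gilbert's graph lowers the critical intensity.
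\end{abstract}

\section{Introduction}

Take a percolation process and \emph{enhance} it, by adding vertices or edges according to a local rule applied at a positive density of places. Does the enhanced process percolate somewhere below the original critical value? This question lies behind most known strict inequalities between critical values. Examples are the inequality $p_c^{\rm site}>p_c^{\rm bond}$ of Grimmett and Stacey~(1998), and its version for Gilbert's graph due to Franceschetti, Penrose and Rosoman~(2010, 2011).

After work of Kesten~(1982) and Menshikov~(1987), Aizenman and Grimmett~(1991) proposed a sufficient condition on lattices: the rule should be able to create a doubly infinite path. Balister, Bollob\'as and Riordan~(2014) found a gap in the proof. They repaired it for bond percolation on $\Z^d$ and for site percolation on the square, triangular and cubic lattices, and left the general case open.

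The necessary and sufficient conditions known to us are all planar. Camia~(2008) proved a converse for monotone rules in two dimensions, and Grimmett and Li~(2024, 2025) settled the rule that adds all diagonals to the faces of a plane quasi-transitive graph. In the continuum, particular rules have been treated, each by its own geometric construction. Here we give one criterion which covers the following two settings.

In the \emph{graph setting}, $\G$ is a connected, locally finite, one-ended, unimodular quasi-transitive graph, and $\Gamma$ is a group of automorphisms with finitely many orbits. This includes every lattice in two or more dimensions and every Cayley graph of a one-ended finitely generated group. We let $X$ be the vertex set, $\mu$ counting measure and $\sim$ adjacency. In the \emph{continuum setting}, $X=\R^d$ with $d\geq2$, $\Gamma$ is the group of translations, $\mu$ is Lebesgue measure, and $x\sim y$ means $|x-y|\le1$.

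A configuration is a locally finite subset $\omega$ of $X$; in the continuum we require that no two of its points be at distance exactly $1$. Let $G(\omega)$ be the graph induced on $\omega$ by $\sim$. If $\omega$ is a Poisson process of intensity $\lambda\mu$, then $G(\omega)$ is site percolation with $p=1-e^{-\lambda}$ in the first setting, and Gilbert's graph in the second. Let $\lambda_c$ be its critical value. Bond percolation is included by passing to the line graph.

An \emph{enhancement} of range $r\ge1$ assigns, measurably, a graph $G(\omega,\alpha)$ on a locally finite subset of $X$ to each configuration $\omega$ and each locally finite set $\alpha$ of \emph{active} points. We require that
\begin{itemize}
\item $G(\omega,\emptyset)=G(\omega)$, the graph $G(\omega,\alpha)$ is increasing in $\alpha$, and any two of its vertices with $x\sim y$ are joined by an edge;
\item edges have length at most $r$, and the restriction of $(\omega,\alpha)$ to the ball of radius $r$ about $x$ determines whether $x$ is a vertex and which edges meet it;
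\item the assignment commutes with $\Gamma$.
\end{itemize}
The enhancement is \emph{monotone} if $G(\omega,\alpha)$ is also increasing in $\omega$. In the enhanced process, $\alpha$ is an independent Poisson process of intensity $s\mu$. On a graph we allow $s=\infty$, meaning $\alpha=X$.

A \emph{ray} is a one-way infinite self-avoiding path. Two rays \emph{diverge} if, for every $L$, only finitely many vertices of one lie within distance $L$ of the other. A pair $(\omega,\alpha)$ with $\alpha$ finite is a \emph{bridge} if $G(\omega)$ has two diverging rays which lie in different components of $G(\omega)$, but in the same component of $G(\omega,\alpha)$. On a graph, the enhancement is \emph{bridging} if a bridge exists.

In the continuum, bridges must not be confined to a set of measure zero. Call a point \emph{free} if its distance from $\alpha$ exceeds $2r$. Call a set of finite pairs \emph{null} if, for every ball, the restriction of the two Poisson processes to that ball almost surely lies outside the set. The enhancement is \emph{bridging} if the finite pairs $(\omega_0,\alpha)$ which can be completed to a bridge, by adding free points to $\omega_0$, do not form a null set. On a graph only the empty set is null, so the two definitions agree.

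\begin{theo}\label{main}
Consider an enhancement in either setting.

(a) If it is bridging, then for every $s>0$ there is a $\delta>0$ such that $G(\omega,\alpha)$ has an infinite component almost surely for all $\lambda>\lambda_c-\delta$.

(b) If it is monotone and not bridging, then for every $s$ and every $\lambda<\lambda_c$, all components of $G(\omega,\alpha)$ are almost surely finite.
\end{theo}

Thus a monotone enhancement lowers the critical value if and only if it is bridging. For the addition of edges this takes the following form.

\begin{theo}\label{edges}
In the graph setting, let $\G'\supset\G$ be a locally finite $\Gamma$-invariant graph on the same vertex set. Then $p_c^{\rm site}(\G')<p_c^{\rm site}(\G)$ if and only if $\G'$ has a doubly infinite induced path which uses an edge not in $\G$ and whose two halves diverge.
\end{theo}

Call an enhancement \emph{essential} if it satisfies the definition of bridging with the word `diverging' deleted. This holds whenever the rule can create a doubly infinite path where there was none (for a non-null set of pairs).

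\begin{theo}\label{gilbert}
Every essential enhancement of Gilbert's graph in $\R^d$, $d\ge2$, is bridging, and so satisfies the conclusion of Theorem~\ref{main}(a).
\end{theo}

On $\Z^d$, adding two half-axes to the configuration in Lemma~6 of Balister, Bollob\'as and Riordan~(2014) gives a bridge, so Theorem~\ref{main} also contains the statement of Aizenman and Grimmett for that lattice. We do not treat graphs with infinitely many ends or nonunimodular graphs. Unimodularity is used only in Lemma~\ref{power}.

Like Aizenman and Grimmett, we compare the derivatives of a connection probability in $\lambda$ and in $s$. Earlier proofs do this by rerouting the two paths that arrive at an arbitrary pivotal vertex, and there are two obstacles to doing so in general. The first is that the paths may run side by side and leave no room for rerouting. We do not reroute such paths. Instead we trace them back to an earlier place which is also pivotal, and show that these configurations carry at most half of the total pivotal probability. The second is that under exponential growth, exponentially many pivotal vertices might be traced back to one place. To exclude this we prove that critical clusters grow subexponentially in a coarse version of their intrinsic metric.

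Discarding badly separated paths is an idea familiar from Kesten~(1987) in the plane. Lemma~\ref{power} is due to Hutchcroft~(2016, 2020) for bond percolation and rests on Aizenman, Kesten and Newman~(1987); we include the argument because we need it for sites. Lemma~\ref{chains} uses the sprinkling of Aizenman et al.~(1983). Strict inequalities obtained by coupling, for covering maps and for long-range models, can be found in Martineau and Severo~(2019) and Bethuelsen and M\"onch~(2025).

\section{Proof of Theorem \ref{main}}

We use the Harris and BK inequalities (Grimmett~(1999)), the Mecke and Margulis-Russo formulae for Poisson processes (Last and Penrose~(2017), Chapters 4 and 19), the mass transport principle (Lyons and Peres~(2016), Section~8.2), and three further known facts.
\begin{itemize}
\item[(F1)] $0<\lambda_c<\infty$. See Meester and Roy~(1996) for the continuum, and Duminil-Copin et al.~(2020) with Grimmett and Stacey~(1998) for graphs.
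\item[(F2)] If $\lambda<\lambda_c$, the probability that a given ball meets a component of $G(\omega)$ with at least $n$ vertices decays exponentially in $n$. See Penrose~(2003), Lemma~10.2, and Antunovi\'c and Veseli\'c~(2008).
\item[(F3)] There is an absolute constant $\kappa$ such that, for any two sets of vertices in a finite graph, either they are joined by two disjoint paths with no edge between them, or some ball of radius $\kappa$ meets every path joining them. See Albrechtsen et al.~(2024), and also Georgakopoulos and Papasoglu~(2023).
\end{itemize}

To treat the two settings together we approximate $\R^d$ by a graph. In the graph setting put $V=X$. In the continuum put $V=\epsilon\Z^d$, where $\epsilon\sqrt d<0.01$ and $\epsilon^{-2}\notin\Z$, and let $\G=G(V)$, which is one-ended and transitive. Elements of $V$ are \emph{sites}, and we fix a site $o$. To \emph{open} a site means, on a graph, to add it to $\omega$. In the continuum it means to add one point within distance $\epsilon_0$ of it, where $\epsilon_0<\epsilon/2$ is so small that two such points are adjacent exactly when their sites are.

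Let $\rho(x,y)$ be the distance in $\G$ between the sites nearest to $x$ and $y$, with ties broken periodically. Adjacent points satisfy $\rho\le2$. Put $B_k(z)=\{x\in X:\rho(x,z)\le k\}$, and let $b_k$ be the largest number of sites in such a ball. In this section distances refer to $\rho$, except for multiples of $r$.

Two remarks will be used repeatedly. Adding or removing free points changes $G(\omega,\alpha)$ only by adding or removing those vertices and their edges to adjacent points of $\omega$. Also, by Fubini's theorem, if every member of a non-null set can be extended to a member of a second set by adding finitely many points, which may range over a set of positive measure, then the second set is non-null.

We start with part (b).

\begin{prop}\label{nec}
If a monotone enhancement has an infinite component with positive probability for some $s$ and some $\lambda<\lambda_c$, then it is bridging.
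\end{prop}

\noindent{\bf Proof of Proposition~\ref{nec}.}
Fix a doubly infinite geodesic $(x_i)$ of $\G$, and put $K^\pm=\bigcup_{i\ge0}B_{i/4}(x_{\pm i})$. By (F2), almost surely, for all large $|i|$ the components of $G(\omega)$ meeting $B_2(x_i)$ lie in $B_{|i|/8}(x_i)$. Let $\pi$ be a ray of $G(\omega,\alpha)$, and join the sites nearest to its successive vertices by geodesics, forming a walk $\pi'$ in $\G$.

We claim that, for one of the two signs, there are rays $Q$ of $\G$ which avoid $K^\pm$, lie arbitrarily far from $o$, and start at the site nearest to a vertex of $\pi$. If $\pi'$ visits $K^-$ finitely often, its tails contain such rays. Otherwise there are vertices of $\pi$ in $B_{i/3}(x_{-i})$ with $i$ arbitrarily large. From such a vertex go to $x_{-i}$ by a shortest path and continue in the negative direction; this avoids $K^+$. By symmetry, suppose the rays $Q$ avoid $K^+$.

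Let $Q'$ be a ray of $\G$ which starts at the site nearest to the first vertex of $\pi$ and eventually follows $(x_i)$ in the positive direction. Apart from a bounded set, $Q'$ and the components of $G(\omega)$ within distance $2$ of it lie in $\bigcup_{i\geq0}B_{i/8}(x_i)$. Take $Q$ far enough from $o$, and open the sites of $Q$ and $Q'$. This gives two diverging rays in different components of the unenhanced graph. By monotonicity, a finite part of $\pi$ joins them in the enhanced graph.

All this remains true if we first restrict $(\omega,\alpha)$ to a large ball, so we obtain a bridge. There are countably many choices for the ball and for the set of opened sites within distance $3r$ of it. The other opened sites are free, so the Fubini remark shows that the enhancement is bridging. \eop

For the rest of this section the enhancement is bridging. Fix a ball $I$ about $o$ such that the pairs in the definition with $\alpha\subset I$ form a non-null set. The next lemma says that a bridge can be inserted into any long geodesic.

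\begin{lemm}\label{gadget}
Given $t$, the following holds for all large $\ell$. For every geodesic $(x_i)_{|i|\le\ell}$ of $\G$ with $\rho(o,x_0)\le t$, there is a non-null set of finite pairs $(\omega_1,\alpha_1)$ with $\alpha_1\subset I$ such that

(i) $\omega_1$ consists of points of $B_{\ell/2}(x_0)$ and the opened sites $x_i$, $\ell/2<|i|\le\ell$;

(ii) the points at $x_{-\ell}$ and $x_\ell$ are connected in $G(\omega_1,\alpha_1)$ but not in $G(\omega_1)$.
\end{lemm}

\noindent{\bf Proof.}
Once $\ell$ is large, the property passes from a geodesic to its extensions, by opening the new sites. By K\"onig's lemma it is therefore enough to show that each doubly infinite geodesic $(x_i)$ has arbitrarily long central segments with the property.

Take a pair $(\omega_0,\alpha)$ with $\alpha\subset I$ and a completion $(\omega,\alpha)$ to a bridge. We may assume that the two rays are induced paths of $G(\omega)$. Let $F_0$ consist of $\omega_0$ and the points of $\omega$ on a path of $G(\omega,\alpha)$ between their first vertices. Let $F$ be the union of $F_0$ with long initial segments of the rays, and let $Q_1,Q_2$ be the remaining tails, starting at $u_1,u_2$. If the segments are long enough, then $\rho(Q_1,Q_2)>4\kappa$, and $u_1,u_2$ are the only vertices of the tails with a neighbour in $F$. Using only the points of $F\cup\{u_1,u_2\}$, the vertices $u_1$ and $u_2$ are connected with the enhancement but not without it.

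Let $W$ consist of $Q_1$, $Q_2$ and all sites outside a ball so large that they are free and have no neighbours in $F$. In the continuum, perturb the tails so that no distance is exactly $1$. Since $\G$ is one-ended, after any finite set is removed from $G(W)$, all but finitely many of the remaining points lie in one component. In particular $G(W)$ has rays $Q^\pm$ from $u_1$ which eventually follow $(x_i)$ in the two directions. Choose $m$ so large that $X^\pm=\{x_{\pm i}:i\ge m\}$ lies in $Q^\pm\setminus\{u_1,u_2\}$ and has distance more than $4\kappa$ from $Q^\mp$. Contract $X^\pm$ to single vertices $x^\pm$.

No ball of radius $\kappa$ in the contracted graph separates $\{u_1,u_2\}$ from $\{x^+,x^-\}$. Indeed, a ball containing $x^\pm$ misses $Q^\mp$. Any other ball is a finite ball of $G(W)$; it misses $Q_1$ or $Q_2$, and that ray is connected to $X^+$ outside the ball. Only finitely many balls of $G(W)$ of this radius meet a given finite path, so finitely many paths witness these facts, and we may apply (F3) to the subgraph they induce. We obtain two disjoint paths from $\{u_1,u_2\}$ to $\{x^+,x^-\}$ with no edge between them.

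Form the union of $F$, these two paths, $X^+$ and $X^-$. In this configuration $X^+$ and $X^-$ are connected with the enhancement but not without it. Truncating it gives (i) and (ii) for all large $\ell$. The points outside $\omega_0$ are free and, in the continuum, may be moved slightly. By countable additivity and the Fubini remark, the pairs satisfying (i) and (ii) form a non-null set for all large $\ell$. \eop

Since $G(\omega,\alpha)$ is increasing in $\alpha$, we may confine the active points to well separated islands. Choose an integer $h\ge10$ such that $B_h(o)$ contains every point within distance $3r$ of $I$. Let $Y$ be a maximal set of sites in the orbit of $o$ with mutual distances exceeding $10h$, and choose $t$ so that every site is within distance $t$ of $Y$. For $y\in Y$, the \emph{island} $I_y$ is the copy of $I$ centred at $y$. From now on $\alpha$ has intensity $s$ on the islands and $0$ elsewhere, and the intensity of $\omega$ is allowed to be any function with values in $[\lambda_c/2,2\lambda_c]$. Fix $\ell\ge20(h+t)$ as in Lemma~\ref{gadget}, and set
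\[
K=10\ell,\qquad j=2K .
\]

For a site $z$, let $U_k(z)$ be the set of sites lying in $B_k(z)$, or in $B_{2h}(y)$ for some $y\in Y$ with $\rho(y,z)\le k+2h$. It is connected. The \emph{domain} $D=D_k(z)$ consists of $U=U_k(z)$ and its neighbours on a graph, and of the points within Euclidean distance $3$ of $U$ in the continuum. Domains have three properties.

First, $B_k(z)\subset D\subset B_{k+5h}(z)$.

Second, each $B_h(y)$, $y\in Y$, is contained in $D$ or disjoint from it. Hence the \emph{exterior graph}, by which we mean the subgraph of $G(\omega,\alpha)$ induced outside $D$, is determined by the restriction of $(\omega,\alpha)$ to $X\setminus D$. The corresponding statement holds inside $D$, and the edges between the two parts are just the pairs $x\sim x'$ of points of $\omega$.

Third, each point $a\in D$ with a neighbour outside $D$ has a \emph{lead}. This is a path of at most four sites, ending in $U$, which when opened lies in $D$, is connected to $a$, and has no neighbours outside $D$ other than neighbours of $a$. On a graph take a neighbour of $a$ in $U$. In the continuum let $u$ be a site of $U$ nearest to $a$, so that $2<|a-u|\le3$, and put $e=(a-u)/|a-u|$. Take the sites nearest to $a-0.9e$, $a-1.8e$, $a-2.7e$, followed by $u$. Only the first can have neighbours outside $D$. If $x\notin D$ and $|x-a|>1$, then $|x-u|\ge|a-u|$ gives $(x-a)\cdot e\ge-|x-a|^2/4$, whence
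\[
|x-(a-0.9e)|^2\ge0.55|x-a|^2+0.81>1.1^2 ,
\]
as required.

Call $B_1(o)$ the \emph{source} and $X\setminus B_{2n}(o)$ the \emph{target}, and let $A_n$ be the event that a path of $G(\omega,\alpha)$ joins them. We only consider domains that meet neither. A vertex of the exterior graph of $D$ is \emph{red} (for $D$) if it is connected in that graph to the source, and \emph{blue} if it is connected in that graph to the target. Let $M_k(z)$ be the event that, for $D_k(z)$, no vertex has both colours, but some vertex of each colour is adjacent to a point of $D_k(z)$. This event depends only on the configuration outside $D_k(z)$, and it must occur if a change inside $D_k(z)$ affects $A_n$. Also $M_{k'}(z)\subset M_k(z)$ if $k\ge k'+6h$.

We use two notions of pivotality. For a site $z$ let $P_1(z)=P[M_j(z)]$. For $y\in Y$, let $P_2(y)$ be the probability that $A_n$ occurs but fails when the active points in $I_y$ are removed.

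\begin{lemm}\label{russo}
Let $Z$ be a finite set of sites $z$ for which $D_j(z)$ meets neither source nor target. Let $\omega$ have intensity $\lambda$ on $\bigcup_{z\in Z}B_0(z)$, and a fixed intensity elsewhere. Then for $0<s\le1$,
\[
\Big|\frac{\partial P[A_n]}{\partial\lambda}\Big|\le\sum_{z\in Z}P_1(z),
\qquad
\sum_{y\in Y}P_2(y)\le e^{\mu(I)}\,\frac{\partial P[A_n]}{\partial s}.
\]
\end{lemm}

\noindent{\bf Proof.}
By the Margulis-Russo formula, each derivative is the integral over $x$ of the expected change in ${\bf 1}_{A_n}$ when $x$ is added to the relevant process. The first bound follows since $\mu(B_0(z))\le1$. For the second, let $f_u(x)$ be the probability that adding $x$ to $\alpha$ changes ${\bf 1}_{A_n}$, when the intensity of $\alpha$ on $I_y$ is lowered to $u$. Comparing densities gives $f_u\le e^{\mu(I)}f_s$. Therefore
\[
P_2(y)=\int_0^s\!\int_{I_y}f_u\,d\mu\,du\le e^{\mu(I)}\int_{I_y}f_s\,d\mu ,
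\]
and we sum over $y$. \eop

Most of the work lies in the next lemma. Given $R$, for $i=1,2$ let $V_i$ be the set of sites at distance more than $iR$ from both source and target.

\begin{lemm}\label{key}
There exist $R$, $\lambda_+\in(\lambda_c,2\lambda_c]$ and $s_1\in(0,1]$, and for each $s_0\in(0,s_1]$ a constant $C$, with the following property. If the intensity of $\omega$ takes values in $[\lambda_c/2,\lambda_+]$ and $s\in[s_0/2,s_0]$, then for every $n$ there are numbers $w(z,y)\ge0$ such that
\begin{align}
P_1(z)&\le C\sum_{y\in Y\cap B_R(z)}P_2(y)+\sum_{y\in V\cap B_R(z)}w(z,y)&&(z\in V_2),\label{row}\\
\sum_{z\in V_2}w(z,y)&\le\tfrac12P_1(y)&&(y\in V_1).\label{col}
\end{align}
\end{lemm}

We need three preparatory results. The first deals with paths that enter a domain $D$ far apart. A red (blue) \emph{entry point} of $D$ is a point of $\omega\cap D$ adjacent to a red (blue) vertex. A pair $(a,b)\in D^2$ is \emph{clean} if $a$ is adjacent to a red vertex, $b$ is adjacent to a blue vertex, and the exterior graph with $a$ and $b$ added has no path from source to target. Let $S_k(z)$ be the event that $\omega\cap D_k(z)$ contains a clean pair with $\rho(a,b)>K$.

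\begin{lemm}\label{sep}
For $k\ge j$ and $s_0\in(0,1]$ there is a constant $C$, independent of $n$ and $z$, such that for $s\in[s_0/2,s_0]$,
\[
P[S_k(z)]\le C\sum_{y\in Y\cap D_k(z)}P_2(y).
\]
\end{lemm}

\noindent{\bf Proof.}
Fix the configuration outside $D=D_k(z)$, and a clean pair with $\rho(a,b)>K$. Build a route from $a$ to $z$ as follows. Take the lead of $a$, then at most $4h$ steps in $U_k(z)$ to reach $B_k(z)$, then a geodesic to $z$. Before the geodesic begins, the route stays within $5h$ of $a$, and so at distance at least $k-6h$ from $z$. Build a route from $b$ in the same way.

For $|i|\le\ell$, let $x_i$ be the site of the first geodesic at distance $k-2\ell-i$ from $z$. Choose $y\in Y$ with $\rho(y,x_0)\le t$. Let $H(a,b)$ be the set of configurations in $D$ which consist of a pair from Lemma~\ref{gadget} for this segment, with its active points in $I_y$, together with the other sites of the two routes opened, and nothing else. These other sites lie outside $B_\ell(x_0)$, as the next paragraph shows. Up to symmetry there are finitely many segments. Hence, restricting $H(a,b)$ to configurations with at most $N$ points for a suitable constant $N$, we have $P[H(a,b)]\ge c>0$, where $c$ depends only on $k$ and $s_0$.

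The ball $B_\ell(x_0)$ and the first route up to $x_{\ell}$ lie within $4\ell$ of $a$, and at distance at least $k-3\ell$ from $z$. Every point of the second route at distance at least $k-4\ell$ from $z$ is within $5\ell$ of $b$. Since $K=10\ell$, the second route is not adjacent to that ball or to that part of the first route. Comparing distances from $z$, we see that when $a$ and $b$ are added to a member of $H(a,b)$, any connection between them inside $D$ must pass from $x_{-\ell}$ to $x_\ell$ within $B_\ell(x_0)$. So they are connected inside $D$ with the active points, and not without them.

Only $a$, $b$ and their leads have neighbours outside $D$, and the leads have no new ones. As $(a,b)$ is clean, $A_n$ occurs with the active points of $I_y$ and fails without them.

Let $\nu$ be the intensity measure of $\omega$, and ${\cal S}$ the set of clean pairs with $\rho(a,b)>K$. The Mecke formula gives $P[S_k(z)]\le E[\nu^2({\cal S})]$, and also
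\[
c\,E[\nu^2({\cal S})]\le E\sum_{a\ne b\in\omega\cap D}{\bf 1}\big\{(a,b)\in{\cal S},\ (\omega-\delta_a-\delta_b,\alpha)|_D\in H(a,b)\big\}.
\]
The last sum is at most $(N+2)^2$, and it vanishes unless the event defining $P_2(y)$ occurs for some $y\in Y\cap D$. \eop

The other two results concern unenhanced site percolation on a graph of exponential growth, meaning that $g=\lim b_k^{1/k}>1$. Write $p_c=1-e^{-\lambda_c}$, and let $\CC_v$ be the open cluster of $v$, which is empty if $v$ is closed.

\begin{lemm}\label{power}
If $g>1$, there is a $c>0$ such that $\max_vP_{p_c}[|\CC_v|\ge M]\le M^{-2c}$ for all large $M$.
\end{lemm}

\noindent{\bf Proof.}
Let $p_c/2\le p<p_c$; the constants below do not depend on $p$. Mark each site independently with probability $\xi$, and call a cluster marked if it contains a marked site. If $x$ is closed, let $N_x$ be the number of marked clusters adjacent to $x$, and otherwise put $N_x=0$. If $\CC_x$ is marked, then either $x$ is marked or closing $x$ gives $N_x\ge1$. So $P[N_x\ge1]\ge\frac{1-p}pP[\CC_x\mbox{ marked}]-\xi$.

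Let $x$ be the random root of the mass transport principle, which charges every orbit. Let each closed site spread unit mass evenly over each adjacent marked cluster. This gives $E[N_x]=E[\,|\partial\CC_x|/|\CC_x|;\ \CC_x\mbox{ marked}]$, where $\partial$ denotes the outer vertex boundary. Hence
\[
P[N_x\ge2]\le\xi+E\left[\frac{\big||\partial\CC_x|-\frac{1-p}p|\CC_x|\big|}{|\CC_x|}\min(1,\xi|\CC_x|);\ x\mbox{ open}\right].
\]
When the cluster is explored one site at a time, the numerator is the modulus of a centred random walk with bounded steps, stopped by time $b_1|\CC_x|$. Apply Doob's inequality on each event $2^i\le|\CC_x|<2^{i+1}$. The expectation is at most $C\sum_i2^{-i/2}\min(1,\xi2^i)$, and so $P[N_v\ge2]\le C\sqrt\xi$ for every site $v$.

Let $\tau_l$ be the least connection probability between two sites at distance at most $l$. By Harris' inequality $\tau_l^m\le\tau_{lm}\le\max_vE|\CC_v|/b_{lm}$, and so $\tau_l\le g^{-l}$ by (F2). Let $u,v$ attain $\tau_l$. If they lie in distinct marked clusters, open the sites of a geodesic between them one at a time. Just before they become connected, the next site $x$ has $N_x\ge2$. Using Harris' inequality again,
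\[
P[\CC_u\mbox{ marked}]\,P[\CC_v\mbox{ marked}]\le g^{-l}+C^l\sqrt\xi .
\]
The probabilities on the left are comparable for all sites. Take $\xi=1/M$, take $l$ to be a small multiple of $\log M$, and let $p\uparrow p_c$. \eop

Set $L=3j$. Let $\KK_k(v)$ be the set of endpoints of self-avoiding paths from $v$, open except possibly at $v$, which can be cut into $k$ consecutive pieces, each with its two ends at distance at most $2L$. Pieces may be trivial, and they may be arbitrarily long. Put $a_k=\max_vE_{p_c}|\KK_k(v)|$.

\begin{lemm}\label{chains}
If $g>1$, then $a_k^{1/k}\to1$ as $k\to\infty$.
\end{lemm}

\noindent{\bf Proof.}
The BK inequality gives $a_{k+l}\le a_ka_l$, so $\beta=\lim k^{-1}\log a_k$ exists in $[0,\infty)$. Fix $\gamma\in(0,1)$, and $C_\gamma$ such that $a_k\le C_\gamma e^{(\beta+\gamma)k}$ for all $k\ge0$. Let $M$ be large, and call a piece \emph{long} if it has more than $M$ edges. By Lemma~\ref{power}, a long piece starts at a given site with probability at most $M^{-c}$. Put $\delta=4\gamma/(c\log M)$ and $m=\lceil\delta k\rceil$.

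Consider first the endpoints of paths with at least $m$ long pieces. Select $m$ of these pieces, and apply the BK inequality to them and to the $m+1$ remaining stretches. The expected number of such endpoints is at most
\[
\binom km\,(b_{2L}M^{-c})^m\,C_\gamma^{m+1}e^{(\beta+\gamma)k}\le C_\gamma M^{-cm/2}e^{(\beta+\gamma)k}\le C_\gamma e^{(\beta-\gamma)k},
\]
where we used $\binom km\le(e/\delta)^m$ and took $M$ large.

For any other $x\in\KK_k(v)$, replace each long piece by a geodesic of $\G$. This gives a walk from $v$ to $x$ with at most $Mk$ steps and at most $2L\delta k+1$ closed sites. Now resample each site with probability $\zeta=\gamma/M$, making a resampled site open with probability $p_c/2$. The result is percolation with a parameter $p'<p_c$. For large $M$, the walk is now open with conditional probability at least
\[
(1-\zeta)^{Mk+1}(\zeta p_c/2)^{2L\delta k+1}\ge\tfrac12M^{-2}e^{-(2+16L/c)\gamma k}.
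\]
Summing over $x$,
\[
a_k\le C_\gamma e^{(\beta-\gamma)k}+2M^2e^{(2+16L/c)\gamma k}\max_vE_{p'}|\CC_v| .
\]
The last factor is finite by (F2). Letting $k\to\infty$ gives $\beta\le(2+16L/c)\gamma$, and $\gamma$ was arbitrary. \eop

\noindent{\bf Proof of Lemma~\ref{key}.}
In each of the two cases below, $R$ is taken so large that all the domains used for a site $z$ lie in $B_R(z)$.

Suppose first that $g=1$, which includes the continuum. Let $T_k(z)$ be the event that $M_k(z)$ occurs, $D_k(z)$ has entry points of both colours, and its set of entry points has diameter at most $2K$. We claim that
\begin{equation}\label{split}
M_{k-6h}(z)\subset S_k(z)\cup T_k(z).
\end{equation}
On $M_{k-6h}(z)$, the domain $D_k(z)$ has entry points of both colours. They all lie outside $D_{k-6h}(z)$, so each red one forms a clean pair with each blue one. If $S_k(z)$ fails, every such pair is within distance $K$, and $T_k(z)$ occurs.

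Given the configuration outside $D_k(z)$, the entry points form a Poisson process, of total mass $u$ say. Any ball of radius $2K$ has mass at most $u_0=2\lambda_cb_{2K}$. By the Mecke formula, the probability that this process is nonempty and has diameter at most $2K$ is at most $\min(1-e^{-u},ue^{u_0-u})$. The supremum of this over $u$ is some $\vartheta<1$. Thus
\begin{equation}\label{kill}
P[T_k(z)]\le\vartheta\,P[M_k(z)].
\end{equation}

On $T_k(z)$, let $y$ be the site nearest to an entry point. Then $D_j(y)$ contains all the entry points. It is therefore reached from both source and target, and it meets every path between them. So $M_j(y)$ occurs, and
\begin{equation}\label{mouth}
P[T_k(z)]\le\sum_{y\in V\cap B_{k+5h}(z)}P_1(y).
\end{equation}
Put $k_i=j+6hi$. Apply (\ref{split}) for $k_1,\dots,k_m$, using (\ref{kill}) at all but the last step and (\ref{mouth}) at the last. We get
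\[
P_1(z)\le\sum_{i=1}^mP[S_{k_i}(z)]+\vartheta^{m-1}\sum_{y\in V\cap B_{k_m+5h}(z)}P_1(y).
\]
Since $g=1$, we can choose $m$ with $\vartheta^{m-1}b_{k_m+5h}\le1/2$. Let $w(z,y)=\vartheta^{m-1}P_1(y)$ if $\rho(z,y)\le k_m+5h$, and $w(z,y)=0$ otherwise. Then (\ref{col}) holds, and (\ref{row}) follows from Lemma~\ref{sep}.

Now suppose that $g>1$, so that we are in the graph setting. We begin by fixing constants. Let $1/C_0$ be a positive lower bound, valid for $s\le1$, on the probability that a domain $D_j(z)$ has no open or active site. Then
\begin{equation}\label{off}
P_1(z)\le C_0\,P[M_j(z)\setminus A_n].
\end{equation}
Put $\vartheta=1-\exp(-2\lambda_cb_K)$. By Lemma~\ref{chains} we can choose $k$ with
\begin{equation}\label{choice}
C_0\,b_L\,\vartheta^{k-1}(a_k+1)\le1/4.
\end{equation}
For $R'>2L(k+1)$, let $\Phi_y$ be the number of sites which belong to $\KK_k(y)$ by a path inside $B_{R'}(y)$, plus $b_{2Lk}$ if an open path from $y$ reaches distance $R'$. This is an increasing function of finitely many sites. By Lemma~\ref{power} we can choose $R'$, and then by continuity $\lambda_+$, so that $E[\Phi_y]\le a_k+1$ at intensity $\lambda_+$, for all $y$. Let $R''$ be an integer larger than $L+2Lk+R'+2r$.

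Next we trace the paths back. Let $\RR$ be the union of the components of $G(\omega,\alpha)$ which meet the source. For a vertex $x$ of $\RR$ within distance $L$ of $V_2$, define a \emph{chain} $y_0=x,y_1,\dots,y_k$ as follows. Put $\RR_{-1}=\RR$, and given $y_i$, let $\RR_i$ be the set of red vertices for $D_L(y_i)$. By a fixed rule, choose a self-avoiding path from the source to $y_i$ in $\RR_{i-1}\cup\{y_i\}$. Let $y_{i+1}$ be the vertex following its last vertex in $\RR_i$, and let $\pi_i$ be its part from $y_{i+1}$ to $y_i$. Then $y_{i+1}$ is a red entry point of $D_L(y_i)$, so the construction can continue, and $\rho(y_i,y_{i+1})\le2L$. The chain is a function of $x$ and the graph $\RR$.

For a site $y$, let ${\cal O}_y$ be the set of vertices that are red or blue for $D_j(y)$. Let $E(x,y)$ be the event that
\begin{itemize}
\item[(i)] $M_j(y)$ occurs, and all sites of $B_{R'}(y)$ are free;
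\item[(ii)] $x\in\RR$, its chain has $y_k=y$, some self-avoiding path in $\RR\setminus{\cal O}_y$ runs through $y_k,\dots,y_0$ in this order, and the balls $B_K(y_i)$, $0<i<k$, are disjoint from each other and from ${\cal O}_y$;
\item[(iii)] each of these balls contains an open site not in $\RR$.
\end{itemize}

Let $z\in V_2$. Suppose that $M_j(z)\setminus A_n$ occurs, that $B_{R''}(z)$ has no active site, and that $S_L(v)$ fails for all $v\in B_{R''}(z)$. We claim that $E(x,y)$ occurs for some $x\in B_L(z)$ and $y\in B_{R''}(z)$.

Take for $x$ a red vertex adjacent to $D_j(z)$. Then $B_L(x)$ contains a vertex connected to the target. As $A_n$ fails, each red entry point of a domain forms a clean pair with each blue one. By induction on $i<k$, the domain $D_L(y_i)$ therefore has a blue entry point within distance $K$ of $y_{i+1}$, and all its entry points lie in $B_{2K}(y_{i+1})$. With $y=y_k$, this gives (i) and (iii).

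It also follows that a path from the source or target cannot reach $D_L(y_i)$ without meeting $B_{2K}(y_{i+1})$. Hence $\RR_{k-1}\subset\dots\subset\RR_0$, and ${\cal O}_y$ misses every $D_L(y_i)$ with $i<k$. Apart from its last vertex, $\pi_i$ lies in $\RR_{i-1}\setminus\RR_i$. So the concatenation of $\pi_{k-1},\dots,\pi_0$ is self-avoiding and misses $\RR_{k-1}$, which contains $\RR\cap{\cal O}_y$. Finally, for $i<l$ the site $y_l$ has a neighbour in $\RR_{l-1}\subset\RR_i$, so $\rho(y_i,y_l)\ge L>2K$. This gives (ii) and proves the claim.

We now estimate $P[E(x,y)]$. Let $\FF$ be generated by $\alpha$, the sites outside $B_{R'}(y)$, and the sets of red and blue vertices for $D_j(y)$. Event (i) belongs to $\FF$. Let $H$ consist of $D_j(y)$ and those sites of $B_{R'}(y)$ which are neither in ${\cal O}_y$ nor adjacent to it. Given $\FF$, on event (i), the sites of $H$ are independent and have their original probabilities, and every open site of $B_{R'}(y)\setminus{\cal O}_y$ lies in $H$.

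The path in (ii) either stays in $B_{R'}(y)$ or reaches distance $R'$ from $y$. So the number of $x$ satisfying (ii) is at most $\Phi_y$, computed from the open sites of $H$, and its conditional mean is at most $a_k+1$.

Condition further on $\RR$. This determines (ii) and the chain, while the sites of $H$ neither in $\RR$ nor adjacent to it are still independent with their original probabilities. Event (iii) requires one of these sites to be open in each of $k-1$ disjoint balls, which has probability at most $\vartheta^{k-1}$. Altogether,
\begin{equation}\label{back}
\sum_xP[E(x,y)]\le\vartheta^{k-1}(a_k+1)\,P_1(y).
\end{equation}

It remains to deal with active sites near $z$. The event $M_{R''}(z)$ contains $M_j(z)$ and is independent of the configuration in $D=D_{R''}(z)$. On this event, if $D$ has no active sites, then $A_n$ fails when all of $D$ is closed and occurs when all of $D$ is open. So for some configuration in $D$ without active sites, changing a single site $y$ affects $A_n$, and then $M_j(y)$ occurs. Consequently, with $C_1$ independent of $s\le1$,
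\begin{equation}\label{active}
P[M_j(z),\ \alpha\cap B_{R''}(z)\ne\emptyset]\le s\,b_{R''}P[M_{R''}(z)]\le C_1s\sum_{y\in D_{R''}(z)}P_1(y).
\end{equation}
Set
\[
w(z,y)=C_0\sum_{x\in B_L(z)}P[E(x,y)]+C_0C_1s\,P_1(y)\,{\bf 1}\{y\in D_{R''}(z)\}.
\]
Then (\ref{row}) follows from (\ref{off}), the claim, (\ref{active}) and Lemma~\ref{sep}. By (\ref{choice}) and (\ref{back}), inequality (\ref{col}) holds once $s_1$ is chosen with $C_0C_1s_1b_{R''+5h}\le1/4$. \eop

We now sum these inequalities. Let $Z$ be the set of sites with $n_0\le\rho(o,z)\le n$, where $n>n_0>2R+1$. Let $\theta_n(\lambda,s)$ be the probability of $A_n$ when $\omega$ has intensity $\lambda$ on $\bigcup_{z\in Z}B_0(z)$ and a fixed intensity $\lambda'\in[\lambda_c,\lambda_+]$ elsewhere.

\begin{prop}\label{diff}
For each $s_0\in(0,s_1]$ there are a constant $C_2$ and numbers $\eta(n_0,n)$, independent of $\lambda'$, with $\lim_{n_0\to\infty}\limsup_{n\to\infty}\eta(n_0,n)=0$ and
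\[
\Big|\frac{\partial\theta_n}{\partial\lambda}\Big|\le C_2\frac{\partial\theta_n}{\partial s}+\eta(n_0,n)
\]
for all $\lambda\in[\lambda_c/2,\lambda_+]$ and $s\in[s_0/2,s_0]$.
\end{prop}

\noindent{\bf Proof.}
Put $\phi(z)=(2/3)^{\rho(z,Z)/R}$, so that $\phi(z)\le\frac32\phi(y)$ when $\rho(z,y)\le R$. Multiply (\ref{row}) by $\phi(z)$, sum over the finite set $V_2$, and use (\ref{col}). This gives $\sum_{V_2}\phi P_1\le Cb_R\sum_YP_2+\frac34\sum_{V_1}\phi P_1$, and so
\[
\sum_ZP_1\le4Cb_R\sum_YP_2+3\sum_{V_1\setminus V_2}\phi P_1 .
\]
By Lemma~\ref{russo} we need only bound the last sum. A bounded number of its sites are near the source, and there $\phi$ tends to zero as $n_0\to\infty$. At the others $\phi$ is exponentially small in $n$. In the continuum there are $O(n^d)$ of them, which is enough.

On a graph we show that the sum of $P_1(z)$ over these other sites is bounded. For such a site $z$, the set $U_{3R}(z)$ meets the target. On $M_j(z)$, take a red path from the source to a neighbour of $D_j(z)$, and let $a$ be its first vertex in $D_{3R}(z)$. Reset this domain so that it has no active sites, and its open sites are $a$ and those of $U_{3R}(z)$. Every vertex outside the domain which is now connected to the source was red for $D_j(z)$ before. So the target vertices connected to the source now form a nonempty subset of $D_{3R}(z)$. This last event therefore has probability at least a constant times $P_1(z)$, and it can occur for only boundedly many $z$ at once. \eop

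\noindent{\bf Proof of Theorem~\ref{main}.}
Part (b) is Proposition~\ref{nec}. For (a), by monotonicity in $\alpha$ we may take $s=s_0\le s_1$. Choose $\delta>0$ with $\delta\le\min(\lambda_c/2,\lambda_+-\lambda_c)$ and $4C_2\delta\le s_0$, and put $\lambda'=\lambda_c+\delta$. Since $\lambda'$ is supercritical, there is a $\theta^*>0$ such that $\theta_n(\lambda',s_0/2)\ge\theta^*$ for all $n$ and $n_0$.

Let $|\lambda-\lambda_c|\le\delta$. Integrating Proposition~\ref{diff} along the segment from $(\lambda',s_0/2)$ to $(\lambda,s_0)$ gives
\[
\theta_n(\lambda,s_0)\ge\theta^*-2\delta\,\eta(n_0,n)\ge\theta^*/2
\]
for a suitable fixed $n_0$ and all large $n$. On $A_n$ there is a path from $B_{n_0+c}(o)$ to the complement of $B_{n-c}(o)$ whose presence depends only on the region where the intensity is $\lambda$, with $c$ a constant determined by the range. Hence, at constant intensity $\lambda$, an infinite component exists with probability at least $\theta^*/2$. This remains true when the active points outside the islands are restored, and the probability is $1$ by the zero-one law. For $\lambda>\lambda_c+\delta$ the unenhanced graph already percolates. \eop

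\section{Proofs of Theorems \ref{edges} and \ref{gilbert}}

\noindent{\bf Proof of Theorem~\ref{edges}.}
Consider the monotone enhancement which adds an edge of $\G'$ between two open sites if either is active. For $s=\infty$ this is site percolation on $\G'$. By Theorem~\ref{main} we must show that a bridge exists exactly when the stated path does.

Given the path, cut it at an edge not in $\G$. Let $\omega$ consist of its vertices, together with geodesics of $\G$ between consecutive vertices far along each half. These geodesics have bounded length. As the path is induced and the halves diverge, no edge of $\G$ joins the two halves of $\omega$ if we start far enough out. Each half contains a ray of $\G$, these rays diverge, and finitely many active sites connect them.

Conversely, given a bridge, consider the subgraph of $\G'$ induced by its two rays and a finite open path of $\G'$ joining them. In this subgraph take a shortest path between the $n$th vertices of the rays. By divergence, these paths consist of a part in the first ray, a part of bounded length meeting a fixed finite set, and a part in the second ray. A subsequence converges to an induced doubly infinite path with a tail in each ray. It uses an edge not in $\G$, since the rays lie in different components of $G(\omega)$. \eop

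\noindent{\bf Proof of Theorem~\ref{gilbert}.}
Let $(\omega_0,\alpha)$ have a completion with two rays as in the definition of an essential enhancement. It suffices to find a completion in which the rays diverge. If the given rays do not diverge, then some coordinate, taken with a suitable sign, is unbounded above on both. Call it the height, and let $e_1$ be the upward unit vector.

Let $F$ consist of $\omega_0$ and the points of $\omega$ on an enhanced path between the first vertices of the rays. Choose a level above $F$ and above all points that are not free. Let $a$ and $b$ be the first points of the two rays above this level, with $b$ at least as high as $a$. Keep only $F$ and the rays up to $a$ and $b$, and move the origin to $a$.

Both $b$ and its predecessor $b'$ have norm greater than $1$, and $|b-b'|\le1$, so they subtend an angle less than $\pi/3$ at the origin. Since $b'$ has negative height, the horizontal component of $b$ is $\xi e_2$ for some unit vector $e_2$ and some $\xi>1/2$. Put $e=\frac{\sqrt3}2e_1-\frac12e_2$, and consider the half-lines
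\[
\{ue:u\ge1\}\qquad\mbox{and}\qquad\{b+ue_1:u\ge0\}.
\]
They diverge, and their $e_2$ coordinates differ by at least $\xi+1/2>1$.

A retained point within distance $1$ of the second half-line is within distance $1$ of $b$. A retained point $x\ne b$ with $|x|>1$ has negative height, so for $u\ge1$,
\[
|ue-x|^2\ge u^2-u|x|+|x|^2\ge u|x|>1 .
\]
These strict inequalities persist if the first half-line is extended slightly towards $a$. Now place points along the two half-lines at spacings less than $1$, with no distance exactly $1$. The new points are free, and they continue $a$ and $b$ to diverging rays without connecting them in the unenhanced graph. The result is a bridge. \eop

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em \itemindent-1.5em \itemsep0pt \parsep0pt}
\item Aizenman, M., Chayes, J.T., Chayes, L., Fr\"ohlich, J. and Russo, L. (1983). On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.} 92.
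\item Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63.
\item Aizenman, M., Kesten, H. and Newman, C.M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111.
\item Albrechtsen, S., Huynh, T., Jacobs, R.W., Knappe, P. and Wollan, P. (2024). A Menger-type theorem for two induced paths. \emph{SIAM J. Discrete Math.} 38.
\item Antunovi\'c, T. and Veseli\'c, I. (2008). Sharpness of the phase transition and exponential decay of the subcritical cluster size for percolation on quasi-transitive graphs. \emph{J. Stat. Phys.} 130.
\item Balister, P., Bollob\'as, B. and Riordan, O. (2014). Essential enhancements revisited. arXiv:1402.0834.
\item Bethuelsen, S.A. and M\"onch, C. (2025). Strict monotonicity of critical points in independent long-range percolation models. arXiv:2510.26314.
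\item Camia, F. (2008). Universality in two-dimensional enhancement percolation. \emph{Random Structures Algorithms} 33.
\item Duminil-Copin, H., Goswami, S., Raoufi, A., Severo, F. and Yadin, A. (2020). Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169.
\item Franceschetti, M., Penrose, M.D. and Rosoman, T. (2010). Strict inequalities of critical probabilities on Gilbert's continuum percolation graph. arXiv:1004.1596.
\item Franceschetti, M., Penrose, M.D. and Rosoman, T. (2011). Strict inequalities of critical values in continuum percolation. \emph{J. Stat. Phys.} 142.
\item Georgakopoulos, A. and Papasoglu, P. (2023). Graph minors and metric spaces. arXiv:2305.07456.
\item Grimmett, G. (1999). \emph{Percolation}, 2nd edition. Springer.
\item Grimmett, G. and Li, Z. (2024). Percolation critical probabilities of matching lattice-pairs. \emph{Random Structures Algorithms} 65.
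\item Grimmett, G. and Li, Z. (2025). Hyperbolic site percolation. \emph{Random Structures Algorithms} 66.
\item Grimmett, G. and Stacey, A. (1998). Critical probabilities for site and bond percolation models. \emph{Ann. Probab.} 26.
\item Hutchcroft, T. (2016). Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. \emph{C. R. Math. Acad. Sci. Paris} 354.
\item Hutchcroft, T. (2020). Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48.
\item Kesten, H. (1982). \emph{Percolation Theory for Mathematicians}. Birkh\"auser.
\item Kesten, H. (1987). Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109.
\item Last, G. and Penrose, M. (2017). \emph{Lectures on the Poisson Process}. Cambridge University Press.
\item Lyons, R. and Peres, Y. (2016). \emph{Probability on Trees and Networks}. Cambridge University Press.
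\item Martineau, S. and Severo, F. (2019). Strict monotonicity of percolation thresholds under covering maps. \emph{Ann. Probab.} 47.
\item Meester, R. and Roy, R. (1996). \emph{Continuum Percolation}. Cambridge University Press.
\item Menshikov, M. (1987). Quantitative estimates and rigorous inequalities for critical points of a graph and its subgraphs. \emph{Theory Probab. Appl.} 32.
\item Penrose, M. (2003). \emph{Random Geometric Graphs}. Oxford University Press.
\end{list}}

\end{document}
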